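\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ss}{\mathbb{S}^m}
\newcommand{\Av}{\mathcal{M}}

\title{Global Convergence of the Thresholding Scheme\\ for the Half-Harmonic Map Heat Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Koch, Melcher and S\"uli showed that thresholding with the Poisson kernel subconverges to a weak solution of the half-harmonic map heat flow from $\T^d$ into $\Ss$. In the critical dimension $d=1$ we prove that, for every $m$ and every initial map of finite energy, the whole family of approximations converges on every bounded time interval, strongly in the energy space and with the optimal order in $L^2$. The limit is smooth for all positive times: the flow from the circle into a sphere of any dimension has no finite-time singularities. We show this by continuing the solution meromorphically and keeping its poles away from the circle. We also determine how the time step $h$ and the spectral cutoff $N$ must be coupled. For $d\le2$ the condition $\liminf hN>0$ is necessary and sufficient for subconvergence in the energy class, and $hN\to\infty$ suffices in all dimensions.
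\end{abstract}

\section{Introduction and main results}\label{sec:intro}

Let $\T^d=\R^d/(2\pi\Z)^d$ and $\Lambda=(-\Delta)^{1/2}$. The half-Dirichlet energy of a map $u\colon\T^d\to\Ss\subset\R^{m+1}$ is $E(u)=\frac12\|\Lambda^{1/2}u\|_{L^2}^2$. Steepest descent in $L^2$ leads to the half-harmonic map heat flow
\begin{equation}\label{eq:flow}
 \partial_tu+\Lambda u=\lambda(u)\,u,\qquad
 \lambda(u)(x)=\frac{c_d}{2}\int_{\R^d}\frac{|u(x)-u(y)|^2}{|x-y|^{d+1}}\,dy,
\end{equation}
where $c_d=\Gamma(\frac{d+1}2)\pi^{-(d+1)/2}$. By a weak solution we mean a distributional solution with $u\in L^\infty(0,T;H^{1/2}(\T^d;\Ss))$ and $\partial_tu\in L^2(\T^d\times(0,T))$ for all $T$.

The stationary solutions are the half-harmonic maps of Da~Lio and Rivi\`ere \cite{DR}. Global weak solutions were constructed by Schikorra, Sire and Wang \cite{SSW}. In the critical dimension $d=1$, Wettstein \cite{Wet} and Struwe \cite{Str} obtained a weak solution that is smooth for $t>0$ except at finitely many times, at which energy concentrates. Wright \cite{Wri} showed that it is the only weak solution with non-increasing energy. We call it the \emph{Struwe solution}. For the harmonic map heat flow of surfaces, singular times do occur \cite{CDY}, and Struwe asked for a corresponding example for \eqref{eq:flow}. Sire, Wei and Zheng \cite{SWZ} conjectured that there is none for maps $\R\to\mathbb S^1$. This was recently proved by Sire, Wei, Wu and Zheng \cite{SWWZ}. Their argument bounds the energy of a real phase of $u$, and so relies on the target being a circle. To our knowledge the question was open for every $m\ge2$.

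The thresholding scheme for \eqref{eq:flow} was introduced by Koch, Melcher and S\"uli \cite{KMS}, following \cite{MBO,EO,LY}. Let $P_h=e^{-h\Lambda}$ be convolution with the Poisson kernel, let $S_N$ be the projection onto the Fourier modes $|k|\le N$, and put $P_h^N=P_hS_N$. Throughout, $N=N(h)\in\mathbb N\cup\{\infty\}$ tends to infinity as $h\to0$. The choice $N=\infty$ gives the untruncated scheme. The iteration is
\begin{equation}\label{eq:scheme}
 u^{n+1}=\Pi(P_h^Nu^n),\qquad \Pi(\xi)=\xi/|\xi|,
\end{equation}
where $\Pi(0)$ is any fixed unit vector. We set $u^h(t)=u^n$ for $nh\le t<(n+1)h$ and $\partial_t^hu^h(t)=(u^h(t+h)-u^h(t))/h$.

The main theorem of \cite{KMS} states that, if $u^0\in H^{1/2}$ and
\begin{equation}\label{eq:old}
 hN-d(d+1)\log(1/h)\to\infty,
\end{equation}
then a subsequence of $u^h$ converges in $L^2$ to an energy-dissipating weak solution, with weak convergence of the mollified derivatives. Koch, Melcher, Nguyen and Reusken \cite{KMNR} subsequently proved first-order convergence in $h$ for sufficiently smooth solutions, on a time interval limited by the Lipschitz constant of $u^0$. For the truncated scheme they require $N\gtrsim|\log h|/h$. In both papers the logarithm serves to make the truncated kernel positive.

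Our main result gives convergence with rates in the critical dimension, with no restriction on the energy or the time interval and no regularity assumption on the solution.

\begin{theorem}\label{thm:main}
Let $d=1$, $m\ge1$ and $u^0\in H^{1/2}(\T;\Ss)$. The Struwe solution $u$ with initial map $u^0$ belongs to $C([0,\infty);H^{1/2})\cap C^\infty(\T\times(0,\infty))$ and satisfies
\begin{equation}\label{eq:energy-equality}
 E(u(t))+\int_0^t\|\partial_tu\|_{L^2}^2\,ds=E(u^0)\qquad\text{for all }t\ge0.
\end{equation}
Assume that
\begin{equation}\label{eq:new}
 \liminf_{h\to0}hN>0.
\end{equation}
Then for every $T>0$, as $h\to0$ and without passing to a subsequence,
\begin{align*}
 u^h&\to u&&\text{in }L^\infty(0,T;H^{1/2}(\T)),\\
 \partial_t^hu^h&\to\partial_tu&&\text{in }L^2(\T\times(0,T)),
\end{align*}
and
\begin{equation}\label{eq:rate}
 \sup_{0\le t\le T}\|u^h(t)-u(t)\|_{L^2}=
 \begin{cases}
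 o(h^{1/2})&\text{in general},\\
 O(h^\sigma)&\text{if }u^0\in H^\sigma,\ \frac12<\sigma\le1.
 \end{cases}
\end{equation}
\end{theorem}

The exponents in \eqref{eq:rate} cannot be improved; see Remark~\ref{rem:sharp}. Our second result removes the logarithm from \eqref{eq:old} in every dimension and shows that \eqref{eq:new} cannot be weakened.

\begin{theorem}\label{thm:cutoff}
Let $d,m\ge1$.
\begin{enumerate}
\item[\textup{(i)}] Assume that $hN\to\infty$, or that $d\le2$ and \eqref{eq:new} holds. Let $u^0\in H^{1/2}(\T^d;\Ss)$. Then every sequence $h\to0$ has a subsequence along which, for all $T>0$,
\begin{align*}
 u^h&\to u&&\text{in }L^\infty(0,T;L^2(\T^d)),\\
 \Lambda^{1/2}P_{h/2}^Nu^h&\rightharpoonup\Lambda^{1/2}u&&\text{in }L^2(\T^d\times(0,T)),\\
 \partial_t^hP_{h/2}^Nu^h&\rightharpoonup\partial_tu&&\text{in }L^2(\T^d\times(0,T)).
\end{align*}
Here $u$ is a weak solution of \eqref{eq:flow}, $u(t)\to u^0$ in $H^{1/2}$ as $t\to0$, and
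\begin{equation}\label{eq:energy-ineq}
 E(u(t))+\int_0^t\|\partial_tu\|_{L^2}^2\,ds\le E(u^0)\qquad\text{for all }t\ge0.
\end{equation}
\item[\textup{(ii)}] If \eqref{eq:new} fails, there are $u^0\in H^{1/2}(\T^d;\Ss)$ and a sequence $h\to0$ along which
\[
 \int_0^h\|\partial_t^hP_{h/2}^Nu^h\|_{L^2}^2\,dt=\frac1h\|P_{h/2}^N(u^1-u^0)\|_{L^2}^2\to\infty.
\]
\end{enumerate}
\end{theorem}

Thus for $d\le2$ the conclusion of (i) holds for all initial maps if and only if \eqref{eq:new} holds. The same is true of the convergence statement in Theorem~\ref{thm:main}. We do not know whether \eqref{eq:new} suffices for $d\ge3$. Also, (ii) concerns convergence in the energy class, and does not exclude mere $L^2$ convergence under weaker conditions.

The proof of (i) starts from the discrete energy identity of \cite{KMS} and makes no use of positivity of the truncated kernel. When $hN$ stays bounded, energy could accumulate near the sphere $|k|=N$ and leave a defect in the limit equation. We exclude this with a Neumann series for the discrete Lagrange multiplier and two classical estimates from harmonic analysis.

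What makes Theorem~\ref{thm:main} global in time is the following regularity theorem.

\begin{theorem}\label{thm:reg}
Let $m\ge1$ and $0<T<\infty$, and let $u\in C^\infty(\T\times[0,T);\Ss)$ solve \eqref{eq:flow}. Then there are $t_0<T$, $K<\infty$ and $\rho\in(0,1)$ such that
\[
 |\widehat u(n,t)|\le K\rho^{|n|}\qquad\text{for all }n\ne0,\ t_0\le t<T.
\]
In particular, all spatial derivatives of $u$ remain bounded as $t\uparrow T$.
\end{theorem}

To prove it we write \eqref{eq:flow} as a Riccati equation along complex characteristics. This continues $u(t)$ meromorphically to an annulus, and a singularity can form only if a finite number $k\ge1$ of poles reach the unit circle. Their total logarithmic distance $\delta(t)$ from the circle satisfies $\delta'=k-\mathcal E/\pi$, where $\mathcal E$ is the energy carried by these poles. An inequality for Hankel forms gives $\mathcal E\le\pi k+C\delta$, so $\delta$ cannot vanish in finite time. The use of poles and Hankel operators is inspired by the theory of the half-wave maps equation, the Hamiltonian counterpart of \eqref{eq:flow}; see G\'erard and Lenzmann \cite{GL1,GL2} and Berntson, Klabbers and Langmann \cite{BKL}.

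Section~\ref{sec:prelim} fixes notation and states the results we quote. Theorems~\ref{thm:cutoff}, \ref{thm:reg} and~\ref{thm:main} are proved in Sections~\ref{sec:compactness}, \ref{sec:reg} and~\ref{sec:error}, respectively.

\section{Preliminaries}\label{sec:prelim}

\subsection{Fourier multipliers and approximate energy}

We write $\widehat f(k)=(2\pi)^{-d}\int_{\T^d}fe^{-ik\cdot x}\,dx$. The norm of $L^2(\T^d)$ is $\|\cdot\|$, and $\langle\cdot,\cdot\rangle$ denotes both its inner product and the pairing of $H^{-1/2}$ with $H^{1/2}$. For $0<h\le1$ we abbreviate
\[
 P=P_h^N,\qquad P^{1/2}=P_{h/2}^N,\qquad L=\frac{1-P}h,\qquad E_h^N(f)=\tfrac12\langle Lf,f\rangle .
\]
The symbols $p(k)=e^{-h|k|}\mathbf 1_{\{|k|\le N\}}$ of $P$ and $\ell=(1-p)/h$ of $L$ satisfy
\begin{equation}\label{eq:symbols}
 \tfrac12\min\{|k|,h^{-1}\}\le\ell(k)\le h^{-1},\qquad
 |k|\,p(k)\le\ell(k)\le\max\{1,(hN)^{-1}\}\,|k|.
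\end{equation}
Under \eqref{eq:new}, dominated convergence therefore gives
\begin{equation}\label{eq:prepared}
 E_h^N(f)\to E(f)\quad\text{and}\quad h\|Lf\|^2\to0\qquad\text{for every }f\in H^{1/2}.
\end{equation}
Since $\Pi(\xi)$ is a point of $\Ss$ nearest to $\xi$, we have
\begin{equation}\label{eq:Pi}
 |\Pi(\xi)-\Pi(\eta)|\le\frac{2|\xi-\eta|}{|\eta|}\quad(\eta\ne0),\qquad
 \bigl\||Pv|-1\bigr\|\le h\|Lv\|\quad(|v|=1).
\end{equation}

The next lemma is needed only for the case of bounded $hN$ in Theorem~\ref{thm:cutoff}(i).

\begin{lemma}\label{lem:disc}
Let $d\le2$. For all positive integers $N,M$ and all $\varepsilon>0$,
\[
 \|S_Nf\|_{L^{4/3}}\le C_\varepsilon N^\varepsilon\|f\|_{L^{4/3}},\qquad
 \|(S_{N+M}-S_N)f\|\le C_MN^{1/8}\|f\|_{L^{4/3}}.
\]
\end{lemma}

\begin{proof}
For $d=1$ use the theorem of M.~Riesz and $|\widehat f(k)|\le\|f\|_{L^1}$. For $d=2$ the second inequality is Sogge's estimate \cite{Sog} for spectral clusters of unit width on a compact surface, applied $M$ times.

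For the first we use the Carleson--Sj\"olin theorem in the following form \cite{CS,Cor}: for fixed $\chi\in C_c^\infty(-2,2)$ and $0<\delta\le\frac18$, the multiplier $\chi((1-|\xi|)/\delta)$ has norm $O(\delta^{-\varepsilon})$ on $L^4(\R^2)$ and on $L^{4/3}(\R^2)$, for every $\varepsilon>0$. No lattice point satisfies $N<|k|<N':=N+\frac1{3N}$. Let $\eta$ be smooth with $\eta=0$ on $(-\infty,\frac12]$ and $\eta=1$ on $[1,\infty)$, and choose $J$ with $8N^2\le2^J<16N^2$. Then $\eta(2^J(1-|\xi|/N'))$ agrees on $\Z^2$ with the symbol of $S_N$. It is the sum of the smooth bump $\eta(8(1-|\xi|/N'))$ and of the terms $\chi(2^j(1-|\xi|/N'))$, $3\le j<J$, where $\chi(s)=\eta(2s)-\eta(s)$. By scaling, its multiplier norm on $L^{4/3}(\R^2)$ is $O(N^\varepsilon)$ for every $\varepsilon>0$. Restricting a continuous multiplier to $\Z^2$ does not increase its norm \cite{dL}.
\end{proof}

\subsection{The flow in dimension one}

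We use the following part of Struwe's theorem, which applies to the target $\Ss$.

\begin{theorem}[{\cite[Theorems 1.1 and 1.2]{Str}}]\label{thm:struwe}
For $u^0\in H^{1/2}(\T;\Ss)$ there is a global weak solution $u$ of \eqref{eq:flow} with $u(0)=u^0$ and non-increasing energy, which is smooth on $\T\times(0,\infty)$ away from finitely many points. At these points energy concentrates. In particular, if $T$ is the first singular time, then $\|u(t)\|_{C^1}$ is unbounded as $t\uparrow T$.
\end{theorem}

The formula for $\lambda$ in \eqref{eq:flow} makes sense for any smooth $f\colon\T\to\R^{m+1}$, and $\lambda(f)=f\cdot\Lambda f-\frac12\Lambda|f|^2$.

\begin{lemma}\label{lem:lambda}
For smooth $f\colon\T\to\R^{m+1}$ and $s\ge0$,
\[
 \|\lambda(f)\|_{L^\infty}\le C\|\partial_xf\|^2,\qquad
 \|\lambda(f)\|_{H^s}\le C\|\partial_xf\|\,\|f\|_{H^{s+1/2}}.
\]
If $|f|=1$ and $s\ge\frac12$, then, with $C$ depending on $s$ and on a bound for $E(f)$,
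\[
 \|\lambda(f)f\|_{H^s}\le C\|f\|_{H^1}\|f\|_{H^{s+1/2}}.
\]
\end{lemma}

\begin{proof}
The first bound follows from Hardy's inequality. The quadratic map $\lambda$ has the symbol $\frac12(|k|+|l|-|k+l|)$, so
\[
 \widehat{\lambda(f)}(n)=2\sum_{l\ge1}l\,\widehat f(-l)\cdot\widehat f(n+l)\qquad(n\ge0).
\]
Hence $|\widehat{\lambda(f)}(n)|^2\le C\|\partial_xf\|^2\sum_{j>|n|}|\widehat f(j)|^2$, and summation over $n$ gives the second bound. By the fractional Leibniz rule and $H^{1/4}\subset L^4$,
\[
 \|\lambda(f)f\|_{H^s}\le C\|\lambda(f)\|_{H^s}\|f\|_{L^\infty}+C\|\lambda(f)\|_{H^{1/4}}\|f\|_{H^{s+1/4}}.
\]
The third bound now follows from the second and from the interpolation inequality $\|f\|_{H^{3/4}}\|f\|_{H^{s+1/4}}\le\|f\|_{H^{1/2}}\|f\|_{H^{s+1/2}}$.
\end{proof}

\section{Thresholding scheme and compactness}\label{sec:compactness}

In this section $d$ is arbitrary. Except in Section~\ref{sec:necessity}, we assume that $u^0\in H^{1/2}(\T^d;\Ss)$ and $hN\ge c>0$. Constants may depend on $u^0$, $c$ and $T$, but not on $h$.

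\subsection{Energy bounds}

Put $a^n=|Pu^n|$ and $V^n=(u^{n+1}-u^n)/h$, and let $a^h$ be the piecewise constant interpolant of $a^n$. The relation $Pu^n=a^nu^{n+1}$ can be written in two ways:
\begin{align}
 a^nV^n+Lu^n&=h^{-1}(1-a^n)\,u^n,\label{eq:explicit}\\
 PV^n+Lu^{n+1}&=h^{-1}(1-a^n)\,u^{n+1}.\label{eq:implicit}
\end{align}

\begin{proposition}[{\cite[Theorem 3.2]{KMS}}]\label{prop:energy}
For every $k\ge0$,
\[
 E_h^N(u^k)+\frac12\int_0^{kh}\Bigl(\|P^{1/2}\partial_t^hu^h\|^2+\|\sqrt{a^h}\,\partial_t^hu^h\|^2\Bigr)dt=E_h^N(u^0).
\]
\end{proposition}

\begin{proof}
We recall the computation, which does not involve the sign of the kernel:
\begin{align*}
 2h\bigl(E_h^N(u^n)-E_h^N(u^{n+1})\bigr)&=\langle u^{n+1},Pu^{n+1}\rangle-\langle u^n,Pu^n\rangle\\
 &=h^2\langle V^n,PV^n\rangle+2h\langle V^n,a^nu^{n+1}\rangle.
\end{align*}
Now use $2V^n\cdot u^{n+1}=h|V^n|^2$ and sum over $n$.
\end{proof}

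By \eqref{eq:symbols} the right-hand side is bounded. Together with \eqref{eq:Pi} this gives, for all $n\ge0$ and $J\ge1$,
\begin{equation}\label{eq:bounds}
 \|1-a^n\|\le\|(1-P)u^n\|\le Ch^{1/2},\qquad \|(1-S_J)u^n\|^2\le C(J^{-1}+h).
\end{equation}
The modes just beyond the cutoff thus have $L^2$ norm $O(h^{1/2})$. For $d\le2$ this can be improved.

\begin{lemma}[No energy at the cutoff]\label{lem:shell}
Let $d\le2$ and $c\le hN\le C$. Fix $M\in\mathbb N$ and put $Q=S_{N+M}-S_N$. Then
\[
 \frac1h\int_0^T\|Qu^h\|^2\,dt\to0\qquad\text{as }h\to0.
\]
\end{lemma}

\begin{proof}
The interval $[0,h)$ contributes $O(h)$. For $n\ge1$ write $v=u^n$, $\gamma=1-a^{n-1}$ and $F=hPV^{n-1}$. Then \eqref{eq:implicit} reads
\begin{equation}\label{eq:gamma}
 (1-P)v+F=\gamma v.
\end{equation}
Let $R=P_h-P=P_h(1-S_N)$. As $RP=QP=0$, we get $Rv=R(\gamma v)$ and $Qv=Q(\gamma v)$. Taking the scalar product of \eqref{eq:gamma} with $v$, we obtain
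\[
 \gamma=\gamma_0+B\gamma+v\cdot F,\qquad\text{where}\quad \gamma_0=1-v\cdot P_hv,\quad B\phi=v\cdot R(\phi v).
\]
Consequently, for every $J\ge1$,
\[
 \gamma=\sum_{j=0}^{J-1}B^j\gamma_0+B^J\gamma+\sum_{j=0}^{J-1}B^j(v\cdot F).
\]
The operator $B$ has norm at most $e^{-c}$ on $L^2$. By Lemma~\ref{lem:disc} it has norm at most $C_JN^{1/(16J)}$ on $L^{4/3}$. The untruncated kernel is a probability density, so $0\le\gamma_0\le2$. Moreover $\int\gamma_0\,dx\le2hE_h^N(v)\le Ch$, whence $\|\gamma_0\|_{L^{4/3}}\le Ch^{3/4}$. We estimate the contribution of the first sum to $Q(\gamma v)$ by Lemma~\ref{lem:disc}, and the other terms in $L^2$:
\[
 \|Qv\|\le C_{J,M}N^{3/16}h^{3/4}+Ce^{-cJ}h^{1/2}+Ch\|P^{1/2}V^{n-1}\|.
\]
Since $N\le C/h$, Proposition~\ref{prop:energy} yields
\[
 \frac1h\int_0^T\|Qu^h\|^2\,dt\le C_{J,M}h^{1/8}+Ce^{-2cJ}+Ch.
\]
Let $h\to0$ and then $J\to\infty$.
\end{proof}

\subsection{Passing to the limit}

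\begin{proof}[Proof of Theorem~\ref{thm:cutoff}\textup{(i)}]
After passing to a subsequence, either $hN\to\infty$ or the hypotheses of Lemma~\ref{lem:shell} hold.

\emph{Compactness.} We have $\|(1-P^{1/2})u^n\|\le\|(1-P)u^n\|\le Ch^{1/2}$. Hence Proposition~\ref{prop:energy} gives
\[
 \|u^h(t)-u^h(s)\|\le C(|t-s|+h)^{1/2}.
\]
Apply the Arzel\`a--Ascoli argument to each Fourier coefficient and use the tail bound in \eqref{eq:bounds}. Along a subsequence, $u^h(t)\to u(t)$ in $L^2$, uniformly on bounded time intervals, where $u\in C([0,\infty);L^2)$, $|u|=1$ and $u(0)=u^0$. Fatou's lemma gives
\begin{equation}\label{eq:fatou}
 E(u(t))\le\liminf E_h^N(u^h(t))\qquad\text{for all }t.
\end{equation}
By \eqref{eq:symbols} and Proposition~\ref{prop:energy}, $\Lambda^{1/2}P^{1/2}u^h$ and $\partial_t^hP^{1/2}u^h$ are bounded in $L^2(\T^d\times(0,T))$. They converge to $\Lambda^{1/2}u$ and $\partial_tu$ as distributions, hence weakly. In the same way $P\partial_t^hu^h(\cdot-h)$, extended by zero to $[0,h)$, converges weakly to $\partial_tu$.

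\emph{The equation.} Let $\Omega$ be a real antisymmetric matrix and $\zeta$ a real trigonometric polynomial with frequencies $|q|\le M$. Test \eqref{eq:implicit} with $\zeta\Omega u^{n+1}$. Since $L$ is symmetric, we find for $t\ge h$
\begin{equation}\label{eq:discrete-law}
 \langle P\partial_t^hu^h(t-h),\zeta\Omega u^h(t)\rangle+\tfrac12\langle u^h(t),[L,\zeta]\Omega u^h(t)\rangle=0.
\end{equation}
The commutator is given by
\[
 [L,\zeta]f=\sum_{k,q}\bigl(\ell(k+q)-\ell(k)\bigr)\widehat\zeta(q)\widehat f(k)e^{i(k+q)\cdot x}.
\]
Split it as $D_h+D_h'$, where $D_h'$ collects the terms in which exactly one of $|k|$, $|k+q|$ exceeds $N$. In $D_h$ we have $|\ell(k+q)-\ell(k)|\le|q|$. Thus $D_h$ is uniformly bounded on $L^2$ and converges strongly to $[\Lambda,\zeta]$.

If $N=\infty$, then $D_h'=0$. Otherwise, in each term of $D_h'$ one frequency has modulus in $(N,N+M]$, the other has modulus in $(N-M,N]$, and $|\ell(k+q)-\ell(k)|\le Ce^{-hN}/h$. With $Q=S_{N+M}-S_N$, \eqref{eq:bounds} gives
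\[
 |\langle u^h,D_h'\Omega u^h\rangle|\le\frac{Ce^{-hN}}h\|Qu^h\|\,\|(1-S_{N-M})u^h\|\le Ce^{-hN}h^{-1/2}\|Qu^h\|.
\]
This tends to zero in $L^1(0,T)$, by \eqref{eq:bounds} if $hN\to\infty$ and by Lemma~\ref{lem:shell} otherwise. Passing to the limit in \eqref{eq:discrete-law}, we get for almost every $t$
\begin{equation}\label{eq:law}
 \langle\partial_tu+\Lambda u,\zeta\Omega u\rangle=0\qquad\text{for all such }\zeta,\Omega.
\end{equation}

This conservation law implies \eqref{eq:flow}, as in \cite{MS,KMS}. Indeed, $H^{1/2}\cap L^\infty$ is an algebra, so Fej\'er means extend \eqref{eq:law} to all $\zeta$ in this space. For a smooth vector field $\varphi$,
\[
 \varphi-(u\cdot\varphi)u=\sum_{i,j}u_j\varphi_i\,(u_je_i-u_ie_j)
\]
is a sum of test functions of the form $\zeta\Omega u$. Finally, $\langle\Lambda u,\eta u\rangle=\int\lambda(u)\eta\,dx$ for $\eta=u\cdot\varphi$, because
\[
 (u(x)-u(y))\cdot\bigl((\eta u)(x)-(\eta u)(y)\bigr)=\tfrac12(\eta(x)+\eta(y))|u(x)-u(y)|^2.
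\]

\emph{Energy dissipation.} Along a further subsequence, $\sqrt{a^h}\,\partial_t^hu^h\rightharpoonup Y$ in $L^2$. Comparing \eqref{eq:explicit} with \eqref{eq:implicit}, we see that
\[
 a^nV^n\cdot\Omega u^n=-Lu^n\cdot\Omega u^n=PV^{n-1}\cdot\Omega u^n\qquad(n\ge1).
\]
By \eqref{eq:bounds}, $\sqrt{a^h}\,u^h\to u$ strongly in $L^2$. Hence $Y\cdot\Omega u=\partial_tu\cdot\Omega u$ for all $\Omega$. So $\partial_tu$ is the tangential part of $Y$, and $|Y|\ge|\partial_tu|$. Now \eqref{eq:energy-ineq} follows from Proposition~\ref{prop:energy}, \eqref{eq:prepared}, \eqref{eq:fatou} and weak lower semicontinuity. Since $u(t)\to u^0$ in $L^2$ and $E(u(t))\le E(u^0)$, the initial map is attained strongly in $H^{1/2}$.
\end{proof}

\subsection{Necessity of the condition on the cutoff}\label{sec:necessity}

\begin{proof}[Proof of Theorem~\ref{thm:cutoff}\textup{(ii)}]
We use maps that depend only on $x=x_1$ and take values in a great circle, identified with the unit circle in $\C$. Let $\delta\in(0,\frac12)$ be small. For a sequence $h_j\to0$ to be chosen, put $N_j=N(h_j)$, $\varepsilon_j=2^{-j}N_j^{-1/2}$, and
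\[
 v_j=\exp\Bigl(ix+i\sum_{1\le l<j}\varepsilon_l\cos N_lx\Bigr),\qquad u^0=\lim_{j\to\infty}v_j.
\]
Set $\varepsilon_0=1$. We choose $h_1,h_2,\dots$ successively so that the $N_j$ increase and
\[
 \varepsilon_j\le\delta\varepsilon_{j-1},\qquad h_jN_j\le\delta\,8^{-j},\qquad\|(1-P_{h_j}^{N_j})v_j\|\le\delta\varepsilon_j.
\]
The last condition can be met because $v_j$ depends only on the earlier choices and $\|(1-P_h^N)v_j\|\le N^{-1}\|\partial_xv_j\|$ when $hN\le1$. Since $\sum_j\varepsilon_j^2N_j<\infty$, we have $u^0\in H^{1/2}$.

Fix $j$ and drop it from the notation. The following errors are measured in $L^2$, with constants depending only on $d$. As $|v-e^{ix}|\le2\delta$,
\[
 u^0=v+i\varepsilon e^{ix}\cos Nx+O(\delta\varepsilon).
\]
The operator $P$ removes the mode $N+1$ and multiplies the mode $1-N$ by $1+O(\delta)$. Therefore
\[
 Pu^0=v\bigl(1+\tfrac i2\varepsilon e^{-iNx}\bigr)+O(\delta\varepsilon),
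\]
and \eqref{eq:Pi} gives $u^1=v(1+\frac i2\varepsilon\cos Nx)+O(\delta\varepsilon)$. It follows that
\[
 P^{1/2}(u^1-u^0)=-\tfrac i4\varepsilon e^{i(1-N)x}+O(\delta\varepsilon).
\]
If $\delta$ is small enough, $h^{-1}\|P^{1/2}(u^1-u^0)\|^2$ is therefore at least a fixed multiple of $\varepsilon_j^2/h_j\ge2^j$.
\end{proof}

\section{Global regularity in the critical dimension}\label{sec:reg}

In this section $d=1$, and we identify $x\in\T$ with $z=e^{ix}$. The dot product is extended bilinearly to $\C^{m+1}$, while $|\cdot|$ is the Hermitian norm. We denote circular means by
\[
 \Av_r[f]=\frac1{2\pi}\int_0^{2\pi}f(re^{ix})\,dx.
\]

\subsection{Meromorphic continuation}

Let $u$ be as in Theorem~\ref{thm:reg}, and set
\[
 \alpha(z,t)=2\sum_{n\ge1}n\,\widehat u(n,t)z^n,\qquad|z|\le1,\quad0\le t<T.
\]
This function is smooth, and it is holomorphic in $z$. Since $|\widehat u(n,t)|\le1$, it is bounded on $\{|z|\le r\}\times[0,T)$ for each $r<1$. On the unit circle $\alpha=\Lambda u-i\partial_xu$, so that $\lambda:=\lambda(u)=\alpha\cdot u$. Thus \eqref{eq:flow} becomes
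\[
 (\partial_t+i\partial_x)u=-\alpha+(\alpha\cdot u)u.
\]
Like any Riccati equation of this type, it is linear in homogeneous coordinates:
\begin{equation}\label{eq:lift}
 (\partial_t+i\partial_x)U+AU=\lambda U,\qquad
 U=\begin{pmatrix}1\\u\end{pmatrix},\quad
 A=\begin{pmatrix}0&\alpha^{\mathsf T}\\\alpha&0\end{pmatrix}.
\end{equation}
The point is that the matrix $A$ is holomorphic in the disc.

\begin{proposition}\label{prop:mero}
There is a smooth map $(f,g)$ from $\{(z,t):0<t<T,\ e^{-t}<|z|\le1\}$ to $\C\times\C^{m+1}$, holomorphic in $z$, with the following properties.
\begin{enumerate}
\item[\textup{(i)}] On $|z|=1$ we have $f\ne0$ and $g=fu$.
\item[\textup{(ii)}] $\partial_tf=z\partial_zf-\alpha\cdot g$.
\item[\textup{(iii)}] As $t\uparrow T$, $(f,g)(\cdot,t)$ converges locally uniformly in $e^{-T}<|z|<1$, and the limit $f_T$ of $f$ does not vanish identically.
\end{enumerate}
\end{proposition}

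\begin{proof}
For $|z|\le1$ and $t<T$ solve the matrix equation
\[
 Y'(s)=-A(ze^{t-s},s)Y(s)\quad(t\le s<T),\qquad Y(t)=I.
\]
For $s$ near $T$ the point $ze^{t-s}$ stays in a compact subset of the open disc, where $A$ is bounded. Hence $G(z,t)=\lim_{s\uparrow T}Y(s)$ exists and is invertible. It is smooth on $\{|z|\le1\}\times[0,T)$ and holomorphic in $z$. Indeed, for $t<t_1<T$ the propagator from $t_1$ to $T$ is a holomorphic function of $ze^t$ in the disc of radius $e^{t_1}$, and on $[t,t_1]$ the coefficients are smooth. Differentiating $G(ze^{t-s},s)Y(s)=G(z,t)$ at $s=t$ gives
\begin{equation}\label{eq:G}
 (\partial_t-z\partial_z)G=GA.
\end{equation}
Gr\"onwall's lemma gives, in operator norm,
\begin{equation}\label{eq:G-I}
 |G(z,t)-I|\le\exp\Bigl(\int_t^T|A(ze^{t-s},s)|\,ds\Bigr)-1.
\end{equation}
In particular $G(\cdot,t)\to I$ locally uniformly in the open disc as $t\uparrow T$.

On the unit circle $z\partial_zG=-i\partial_xG$. So \eqref{eq:lift} and \eqref{eq:G} imply
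\[
 (\partial_t+i\partial_x)(GU)=\lambda\,GU.
\]
Here $\partial_t+i\partial_x$ is twice the Cauchy--Riemann operator in the variable $t+ix$, and $w=e^{t+ix}$ maps $\T\times(0,T)$ conformally onto the annulus $1<|w|<e^T$. The equation $\bar\partial\mu=\phi$ has a smooth solution for every smooth $\phi$ on a planar domain \cite[Theorem 1.4.4]{Hor}. We can therefore find a smooth function $\mu$ on $\T\times(0,T)$ with $(\partial_t+i\partial_x)\mu=\lambda$. Then
\[
 e^{-\mu}GU=\psi(e^{t+ix})
\]
for a holomorphic map $\psi$ from this annulus to $\C^{m+2}$. Define
\[
 \begin{pmatrix}f\\g\end{pmatrix}(z,t)=G(z,t)^{-1}\psi(ze^t).
\]
On $|z|=1$ this equals $e^{-\mu}U$, which proves (i). By \eqref{eq:G} it is annihilated by $\partial_t-z\partial_z+A$, and the first component of this equation is (ii). As $t\uparrow T$ it converges to $\psi(ze^T)$, locally uniformly in $e^{-T}<|z|<1$.

It remains to show that the first component of $\psi$ is not identically zero. For $y>0$,
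\[
 \int_\T|\alpha(e^{-y+ix},s)|^2\,dx=8\pi\sum_{n\ge1}n^2e^{-2ny}|\widehat u(n,s)|^2\le\frac{CE(u(s))}y\le\frac{CE(u(0))}y.
\]
Hence
\[
 \int_\T\int_t^T|A(e^{ix+t-s},s)|\,ds\,dx\le C(T-t)^{1/2}.
\]
By \eqref{eq:G-I}, if $t$ is close to $T$ there is an $x$ with $|G(e^{ix},t)-I|\le\frac12$. As $|U|=\sqrt2$, the first component of $GU$ is nonzero at this point.
\end{proof}

\subsection{The energy carried by the poles}

The next lemma concerns a single map. Its proof uses Kronecker's observation that finitely many poles produce a Hankel form of finite rank (see \cite{Pel}), together with the standard conjugation on a model space.

\begin{lemma}\label{lem:hankel}
Let $v\colon\T\to\Ss$ be smooth, and let $\theta$ be a Blaschke product of degree $k$ with zeros in $\rho<|z|<1$. Suppose that $\theta v$ extends continuously to $\rho\le|z|\le1$ and holomorphically to the interior, and that the resulting extension of $v$ satisfies $|v|\le K$ on $|z|=\rho$. Put $c_n=\Av_1[z^nv]$ and $b_n=\Av_\rho[z^nv]$. Then
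\[
 2\Bigl|\sum_{n\ge1}n\,(c_n-b_n)\cdot\overline{c_n}\Bigr|\le k+\frac{\sqrt{2k}\,K}{(1-\rho)^2}\bigl(1-|\theta(0)|^2\bigr).
\]
\end{lemma}

\begin{proof}
Let $\mathcal H\subset L^2(\T,\frac{dx}{2\pi})$ be the scalar Hardy space, with orthonormal basis $1,z,z^2,\dots$. For $\varphi=\sum\varphi_iz^i$ and $\chi=\sum\chi_jz^j$ in $\mathcal H$ define
\begin{align*}
 \Gamma_c(\varphi,\chi)&=\Av_1[z\varphi\chi v]=\sum_{i,j\ge0}c_{i+j+1}\varphi_i\chi_j,\\
 \Gamma_b(\varphi,\chi)&=\Av_\rho[z\varphi\chi v]=\sum_{i,j\ge0}b_{i+j+1}\varphi_i\chi_j.
\end{align*}
These are symmetric Hilbert--Schmidt bilinear forms with values in $\C^{m+1}$. The sum in the lemma is the Hilbert--Schmidt inner product $(\Gamma_c-\Gamma_b,\Gamma_c)_{\rm HS}$.

The circular means of a holomorphic function on an annulus do not depend on the radius. Hence $\Gamma_c-\Gamma_b$ vanishes when one of its arguments lies in $\theta\mathcal H$. Let $\mathcal K=\mathcal H\ominus\theta\mathcal H$, a space of dimension $k$, and let a prime denote restriction to $\mathcal K\times\mathcal K$. Then
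\begin{equation}\label{eq:HS}
 |(\Gamma_c-\Gamma_b,\Gamma_c)_{\rm HS}|=|(\Gamma_c'-\Gamma_b',\Gamma_c')_{\rm HS}|\le\|\Gamma_c'\|_{\rm HS}^2+\|\Gamma_b'\|_{\rm HS}\|\Gamma_c'\|_{\rm HS}.
\end{equation}

\emph{Estimate of $\Gamma_c'$.} Let $e_1,\dots,e_k$ be an orthonormal basis of $\mathcal K$. Since $\mathcal K=\mathcal H\cap\theta\,\overline{z\mathcal H}$, the functions $\tilde e_i=\theta\,\overline{ze_i}$ form another one. The $2k$ functions $\overline{ze_j}$ and $\theta e_j$ are orthonormal in $L^2(\T,\frac{dx}{2\pi})$. As $v$ is real on the circle, the coefficients of $ve_i$ with respect to them are
\[
 \Av_1[ve_i\,ze_j]=\Gamma_c(e_i,e_j),\qquad\Av_1[ve_i\,\overline{\theta e_j}]=\overline{\Gamma_c(\tilde e_i,e_j)}.
\]
Since $|v|=1$, Bessel's inequality gives
\[
 1=\Av_1\bigl[|ve_i|^2\bigr]\ge\sum_j|\Gamma_c(e_i,e_j)|^2+\sum_j|\Gamma_c(\tilde e_i,e_j)|^2.
\]
Summing over $i$, we obtain $2\|\Gamma_c'\|_{\rm HS}^2\le k$.

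\emph{Estimate of $\Gamma_b'$.} The functional $\varphi\mapsto\varphi_i$ on $\mathcal K$ has norm $\operatorname{dist}(z^i,\theta\mathcal H)$. Comparing $z^i$ with $\overline{\theta(0)}\,\theta z^i$, we see that this distance is at most $(1-|\theta(0)|^2)^{1/2}$. As $|b_n|\le K\rho^n$, the triangle inequality gives
\[
 \|\Gamma_b'\|_{\rm HS}\le\bigl(1-|\theta(0)|^2\bigr)\sum_{i,j\ge0}|b_{i+j+1}|\le\frac K{(1-\rho)^2}\bigl(1-|\theta(0)|^2\bigr).
\]
Insert both estimates into \eqref{eq:HS}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:reg}}

\begin{proof}[Proof of Theorem~\ref{thm:reg}]
Take $f,g$ from Proposition~\ref{prop:mero}, and extend $u(t)$ to the annulus by $u=g/f$.

\emph{Counting the poles.} Choose $\rho_1\in(e^{-T},1)$ such that $f_T$ has no zero on $|z|=\rho_1$. For $t$ near $T$, the function $f(\cdot,t)$ has no zero on $|z|=\rho_1$ or on $|z|=1$. By the argument principle, its number of zeros between these circles is finite and independent of $t$. By Hurwitz's theorem, $f_T$ has only finitely many zeros in $\rho_1<|z|<1$.

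We can therefore fix $\rho\in(\rho_1,1)$ such that $f_T$ has no zero in $\rho\le|z|<1$. Repeating the argument, we find $t_0<T$, $K<\infty$ and an integer $k\ge0$ such that, for all $t\in[t_0,T)$:
\begin{itemize}
\item $f\ne0$ and $|u|\le K$ on $|z|=\rho$;
\item $f(\cdot,t)$ has exactly $k$ zeros $z_1(t),\dots,z_k(t)$ in $\rho<|z|<1$, counted with multiplicity.
\end{itemize}
By the choice of $\rho$, these zeros approach the unit circle as $t\uparrow T$. That is,
\begin{equation}\label{eq:depth}
 \delta(t):=\sum_{j=1}^k\log\frac1{|z_j(t)|}\to0\qquad\text{as }t\uparrow T.
\end{equation}

\emph{Motion of the poles.} Jensen's formula for the annulus states that
\[
 \Av_1[\log|f|]-\Av_\rho[\log|f|]=\delta(t)+\nu\log(1/\rho),
\]
where the winding number $\nu$ of $f$ on $|z|=\rho$ does not depend on $t$. Thus $\delta$ is smooth on $[t_0,T)$, even when zeros collide. Define $c_n$ and $b_n$ as in Lemma~\ref{lem:hankel} with $v=u(t)$, so that $\alpha=2\sum_{n\ge1}n\overline{c_n}z^n$. Proposition~\ref{prop:mero}(ii) and the argument principle give
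\[
 \delta'=\operatorname{Re}\,(\Av_1-\Av_\rho)\Bigl[\frac{z\partial_zf}f-\alpha\cdot u\Bigr]
 =k-2\operatorname{Re}\sum_{n\ge1}n\,(c_n-b_n)\cdot\overline{c_n}.
\]
Apply Lemma~\ref{lem:hankel} with the Blaschke product $\theta$ whose zeros are the $z_j(t)$. Since $1-|\theta(0)|^2=1-e^{-2\delta}\le2\delta$, we find
\[
 \delta'\ge-\frac{2\sqrt{2k}\,K}{(1-\rho)^2}\,\delta\qquad\text{on }[t_0,T).
\]
If $k\ge1$, then $\delta(t_0)>0$, and $\delta$ stays bounded away from zero on $[t_0,T)$. This contradicts \eqref{eq:depth}. Hence $k=0$, and $u(t)$ is holomorphic in $\rho<|z|<1$. Therefore $|\widehat u(\pm n,t)|=|c_n|=|b_n|\le K\rho^n$ for $n\ge1$.
\end{proof}

\begin{corollary}\label{cor:global}
For every $u^0\in H^{1/2}(\T;\Ss)$ the Struwe solution lies in $C([0,\infty);H^{1/2})\cap C^\infty(\T\times(0,\infty))$ and satisfies \eqref{eq:energy-equality}.
\end{corollary}

\begin{proof}
If there were a first singular time $T$, Theorem~\ref{thm:reg} applied on $[T/2,T)$ would contradict Theorem~\ref{thm:struwe}. So $u$ is smooth for $t>0$, where $\frac d{dt}E(u)=-\|\partial_tu\|^2$. As $t\to0$ we have $u(t)\to u^0$ in $L^2$ and $E(u(t))\le E(u^0)$, hence $u(t)\to u^0$ in $H^{1/2}$.
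\end{proof}

\section{Error estimates and strong convergence}\label{sec:error}

Let $d=1$ and $hN\ge c>0$, and let $u$ be the solution of Corollary~\ref{cor:global}. Constants may depend on $u^0$, $c$, $T$ and the Sobolev exponents. We show that the scheme is stable in an $L^2$ neighborhood of $u$ whose radius is a small multiple of $h^{1/2}$, and that the local errors add up to $o(h^{1/2})$.

\subsection{Smoothing near the initial time}

\begin{lemma}\label{lem:smoothing}
The quantity $\omega(t)=\bigl(\int_0^t\|u\|_{H^1}^2\bigr)^{1/2}$ is finite. For $0<\tau\le t\le T$ and $s\in\{1,\frac32,2,\dots\}$,
\begin{equation}\label{eq:smoothing}
 \|u(t)\|_{H^1}\le C\|u(\tau)\|_{H^1},\qquad\|u(t)\|_{H^s}\le C\,\omega(t)\,t^{1/2-s}.
\end{equation}
If $u^0\in H^\sigma$ with $\frac12<\sigma\le1$, then $\omega(t)\le Ct^{\sigma-1/2}$ for $t\le T$.
\end{lemma}

\begin{proof}
Choose a smooth $\phi$ and $t_1>0$ such that $\|u(t)-\phi\|_{H^{1/2}}$ is small for $t\le t_1$. Since $\lambda(u)\le2\lambda(\phi)+2\lambda(u-\phi)$, Lemma~\ref{lem:lambda} gives
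\[
 \|\lambda(u)\|\le C+\tfrac12\|\partial_xu\|\qquad(0<t\le t_1).
\]
Write Duhamel's formula from a time $\tau>0$, and apply Young's convolution inequality in time to each Fourier mode. This gives
\[
 \|\partial_xu\|_{L^2(\T\times(\tau,t))}\le C\Bigl(\sum_k\min\{|k|,tk^2\}|\widehat u(k,\tau)|^2\Bigr)^{1/2}+\|\lambda(u)\|_{L^2(\T\times(\tau,t))}.
\]
We absorb the term $\frac12\|\partial_xu\|$ and let $\tau\to0$, using continuity in $H^{1/2}$. The result is
\[
 \omega(t)^2\le Ct+C\sum_k\min\{|k|,tk^2\}|\widehat{u^0}(k)|^2\qquad(t\le t_1).
\]
As $\min\{|k|,tk^2\}\le t^{2\sigma-1}|k|^{2\sigma}$ and $u$ is smooth for $t\ge t_1$, both claims about $\omega$ follow.

Next, pair \eqref{eq:flow} with $u$ in $H^s$, and bound the nonlinear term by $\|\lambda(u)u\|_{H^{s-1/2}}\|u\|_{H^{s+1/2}}$. Lemma~\ref{lem:lambda} and $\|u\|_{H^1}\ge\|u\|\ge1$ give
\[
 \frac d{dt}\|u\|_{H^s}^2+\|u\|_{H^{s+1/2}}^2\le C\|u\|_{H^1}^2\|u\|_{H^s}^2.
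\]
The coefficient $\|u\|_{H^1}^2$ is integrable on $(0,T)$, so Gr\"onwall's lemma gives the first part of \eqref{eq:smoothing}. Averaging over initial times in $(t/4,t/2)$, we also get
\[
 \|u(t)\|_{H^s}^2+\int_{t/2}^t\|u\|_{H^{s+1/2}}^2\le\frac Ct\int_{t/4}^{t/2}\|u\|_{H^s}^2.
\]
The second part follows by induction, starting from $s=1$.
\end{proof}

Since $\partial_tu$ is the tangential part of $-\Lambda u$, we have $\|\partial_tu\|\le\|u\|_{H^1}$. This is square integrable in time, and it is $O(t^{\sigma-1})$ if $u^0\in H^\sigma$. Hence
\begin{equation}\label{eq:modulus}
 \sup_{t,t'\le T,\ |t-t'|\le h}\|u(t)-u(t')\|=o(h^{1/2}),\quad\text{and}\quad O(h^\sigma)\text{ if }u^0\in H^\sigma.
\end{equation}
Here and below $\frac12<\sigma\le1$. Put $v^n=u(nh)$ and $\kappa_n=h\|Lv^n\|^2$. Then $\kappa_0\to0$ by \eqref{eq:prepared}. For $n\ge1$, \eqref{eq:symbols} and \eqref{eq:smoothing} give $\kappa_n\le C\int_{(n-1)h}^{nh}\|u\|_{H^1}^2$. Therefore
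\begin{equation}\label{eq:kappa}
 \max_{nh\le T}\kappa_n\to0,\qquad\sum_{nh\le T}\kappa_n\le C.
\end{equation}

\subsection{Consistency and stability}

\begin{lemma}[Consistency]\label{lem:consistency}
Let $\tau_n=\|\Pi(Pv^n)-v^{n+1}\|$. Then $\sum_{nh\le T}\tau_n=o(h^{1/2})$. If $u^0\in H^\sigma$, the sum is $O(h^\sigma)$.
\end{lemma}

\begin{proof}
By \eqref{eq:Pi}, $\tau_0\le2h\|Lu^0\|+2\|u(h)-u^0\|$. This has the required size, by \eqref{eq:prepared}, \eqref{eq:modulus} and $h\ell(k)\le C(h|k|)^\sigma$.

Let $n\ge1$ and $t=nh$, and write $\lambda=\lambda(u)$. Duhamel's formula can be arranged as $Pv^n=(1-\beta)v^{n+1}-r$, where $\beta=\int_t^{t+h}\lambda\,ds$ and
\[
 r=(P_h-P)v^n+\int_t^{t+h}\Bigl((P_{t+h-s}-1)(\lambda u)+\lambda\,(u-v^{n+1})\Bigr)ds.
\]
By Lemma~\ref{lem:lambda}, $0\le\beta\le C\int_t^{t+h}\|u\|_{H^1}^2\le\frac12$ for small $h$, uniformly in $n$. Thus $\tau_n\le4\|r\|$ by \eqref{eq:Pi}. Lemmas~\ref{lem:lambda} and~\ref{lem:smoothing} and the bound $N^{-1}\le Ch$ give
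\begin{align*}
 \|r\|&\le N^{-3}\|v^n\|_{H^3}+Ch^2\sup_{[t,t+h]}\bigl(\|u\|_{H^1}\|u\|_{H^{3/2}}+\|u\|_{H^1}^3\bigr)\\
 &\le Ch^{1/2}\bigl(\omega(2nh)\,n^{-5/2}+\omega(2nh)^2\,n^{-3/2}\bigr).
\end{align*}
Since $\omega$ is bounded on $[0,2T]$ and $\omega(0+)=0$, the sum over $n$ is $o(h^{1/2})$ by dominated convergence. If $u^0\in H^\sigma$, then using $2\sigma-\frac52\le\sigma-\frac32$ we bound it by
\[
 Ch^\sigma\sum_{n\ge1}n^{\sigma-3}+Ch^{2\sigma-1/2}\sum_{1\le n\le T/h}n^{\sigma-3/2}\le Ch^\sigma.\qedhere
\]
\end{proof}

For stability we start, as in \cite[Lemma 3.1]{KMNR}, from
\begin{equation}\label{eq:contraction}
 |\Pi(\xi)-\Pi(\eta)|^2=\frac{|\xi-\eta|^2-(|\xi|-|\eta|)^2}{|\xi||\eta|}\le\frac{|\xi-\eta|^2}{|\xi||\eta|}\qquad(\xi,\eta\ne0).
\end{equation}
In \cite{KMNR} the denominator is bounded below by $1-Ch$, using Lipschitz bounds and a positive kernel. We instead absorb its effect into the dissipation of $P$. For any measurable $v\colon\T\to\Ss$, the function $\phi=|Pv|-1$ satisfies $\|\phi\|\le h\|Lv\|$ and $\|\partial_x\phi\|\le\|Lv\|$, by \eqref{eq:Pi} and \eqref{eq:symbols}. Since $\|\phi\|_{L^\infty}^2\le C\|\phi\|\|\phi\|_{H^1}$, we get
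\begin{equation}\label{eq:length}
 \bigl\||Pv|-1\bigr\|_{L^\infty}\le Ch^{1/2}\|Lv\|.
\end{equation}

\begin{lemma}[Stability]\label{lem:stability}
There are $\varepsilon_0,C>0$, independent of $h\le1$ and $N$, with the following property. If $v,\tilde v\colon\T\to\Ss$ satisfy $h^{1/2}\|Lv\|\le\varepsilon_0$ and $\|\tilde v-v\|\le\varepsilon_0h^{1/2}$, then
\[
 \|\Pi(P\tilde v)-\Pi(Pv)\|\le\bigl(1+Ch+Ch\|Lv\|^2\bigr)\|\tilde v-v\|.
\]
\end{lemma}

\begin{proof}
Put $w=\tilde v-v$ and $D=\langle Lw,w\rangle^{1/2}$. Since $\ell\le1/h$, we have $h^{1/2}\|L\tilde v\|\le2\varepsilon_0$. For small $\varepsilon_0$, \eqref{eq:length} shows that $|Pv|$ and $|P\tilde v|$ lie in $[\frac12,\frac32]$. Then \eqref{eq:contraction}, \eqref{eq:Pi} and the Cauchy--Schwarz inequality give
\[
 \|\Pi(P\tilde v)-\Pi(Pv)\|^2\le\|Pw\|^2+Ch\bigl(\|Lv\|+\|Lw\|\bigr)\|Pw\|_{L^4}^2.
\]
From $p^2\le1-h\ell$, \eqref{eq:symbols} and $H^{1/4}\subset L^4$ we obtain
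\begin{gather*}
 \|Pw\|^2\le\|w\|^2-hD^2,\qquad\|Lw\|\,\|w\|\le h^{-1/2}D\|w\|\le\varepsilon_0D,\\
 \|Pw\|_{L^4}^2\le C\|Pw\|\,\|Pw\|_{H^{1/2}}\le C\|w\|(\|w\|+D).
\end{gather*}
Consequently
\[
 \|\Pi(P\tilde v)-\Pi(Pv)\|^2\le\|w\|^2-hD^2+Ch\bigl(\|Lv\|\|w\|+\varepsilon_0D\bigr)(\|w\|+D).
\]
If $\varepsilon_0$ is small, Young's inequality bounds the last term by $hD^2+Ch(1+\|Lv\|^2)\|w\|^2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The statements about $u$ alone are Corollary~\ref{cor:global}. We use the preceding estimates with $T+1$ in place of $T$.

\emph{The rate.} Let $e_n=\|u^n-v^n\|$, so that $e_0=0$. By \eqref{eq:kappa}, $\kappa_n\le\varepsilon_0^2$ for small $h$. As long as $e_n\le\varepsilon_0h^{1/2}$, Lemma~\ref{lem:stability} gives
\[
 e_{n+1}\le(1+Ch+C\kappa_n)e_n+\tau_n.
\]
By \eqref{eq:kappa} this implies $e_{n+1}\le C\sum_{j\le n}\tau_j$. By Lemma~\ref{lem:consistency} the right-hand side is $o(h^{1/2})$, uniformly in $n$. So for small $h$ the condition $e_n\le\varepsilon_0h^{1/2}$ persists by induction for all $nh\le T+1$. Lemma~\ref{lem:consistency} and \eqref{eq:modulus} now give \eqref{eq:rate}.

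\emph{Convergence in $H^{1/2}$.} We have $h^{1/2}\|Lu^n\|\le\kappa_n^{1/2}+h^{-1/2}e_n\to0$, uniformly in $n$. Hence, by \eqref{eq:length},
\begin{equation}\label{eq:a-uniform}
 a^h\to1\quad\text{uniformly on }\T\times[0,T].
\end{equation}
Since $u$ is continuous in $H^{1/2}$, it suffices to show that $u^h(t_h)\to u(t)$ in $H^{1/2}$ whenever $h\to0$ and $t_h\to t$ in $[0,T]$. This is clear if $t_h<h$, so let $n=\lfloor t_h/h\rfloor-1\ge0$. By \eqref{eq:symbols},
\[
 \|Pu^n-u(t)\|_{H^{1/2}}\le Ch^{-1/2}e_n+\|v^n-u(t)\|_{H^{1/2}}+\|(1-P)u(t)\|_{H^{1/2}}\to0.
\]
By \eqref{eq:a-uniform}, $u^h(t_h)=\Phi(Pu^n)$, where $\Phi$ is a Lipschitz map that agrees with $\Pi$ on $|\xi|\ge\frac12$. Composition with a Lipschitz map is continuous on $H^{1/2}$, by dominated convergence in the double integral that defines the seminorm. Thus $u^h(t_h)\to\Phi(u(t))=u(t)$.

\emph{Convergence of the time derivative.} Let $k=\lceil T/h\rceil$. By \eqref{eq:symbols},
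\[
 E_h^N(u^k-u(T))\le h^{-1}e_k^2+CE(v^k-u(T))\to0.
\]
With \eqref{eq:prepared} this gives $E_h^N(u^k)\to E(u(T))$ and $E_h^N(u^0)\to E(u^0)$. Proposition~\ref{prop:energy}, \eqref{eq:a-uniform} and \eqref{eq:energy-equality} then yield
\[
 \limsup_{h\to0}\int_0^T\bigl(\|P^{1/2}\partial_t^hu^h\|^2+\|\partial_t^hu^h\|^2\bigr)dt\le2\int_0^T\|\partial_tu\|^2\,dt.
\]
In particular, both $P^{1/2}\partial_t^hu^h$ and $\partial_t^hu^h$ are bounded in $L^2(\T\times(0,T))$, and they converge weakly to $\partial_tu$. By lower semicontinuity their norms converge as well, so the convergence is strong.
\end{proof}

\begin{remark}\label{rem:sharp}
The exponents in \eqref{eq:rate} are determined by the regularity of $u^0$. Suppose that the error is $O(h^\gamma)$ for some $\gamma>0$. Since $u^h=u^0$ on $[0,h)$, we have $\|u(t)-u^0\|\le Ct^\gamma$ for small $t$. With \eqref{eq:smoothing} this gives
\[
 \|(1-S_J)u^0\|\le Ct^\gamma+C_s(Jt)^{-s}.
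\]
Taking $t=J^{\eta-1}$ with $\eta>0$ small and $s$ large, we find $u^0\in H^{\gamma'}$ for every $\gamma'<\gamma$. Moreover, piecewise constant functions can approximate $u$ with error $o(h)$ only if $u$ is stationary.
\end{remark}

\end{document}
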